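\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\title{On positively curved surfaces with conjugate geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The conjugacy problem for geodesic flows is solved for closed surfaces of positive curvature. The round projective planes are the only ones determined by their geodesic flow. Every other one has non-isometric deformations, with any number of parameters, whose flows are smoothly conjugate. It is also shown that every reversible Finsler metric close to such a surface has the geodesic flow of a Riemannian metric.
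\end{abstract}

\section{Introduction}

Two Riemannian surfaces have conjugate geodesic flows if some diffeomorphism between their unit tangent bundles carries one flow to the other, time included. They then have the same area and the same length spectrum. The conjugacy problem asks which metrics are determined up to isometry by their flow; see \cite{BM,CK}. The basic example of a metric that is not so determined is the round sphere. As Weinstein observed, it has the same flow as the Zoll spheres (see \cite{Besse} and \cite[Appendix B]{ABHS1}). On the other hand rigidity holds in negative curvature, by Otal \cite{Otal} and Croke \cite{Croke}, and among Anosov surfaces, by Guillarmou, Lefeuvre and Paternain \cite{GLP}.

This article treats the opposite sign of the curvature. We prove that a closed surface of positive curvature is determined by its geodesic flow if and only if it is a projective plane of constant curvature. Arbitrarily close to any other one there are, for every $N$, families with $N$ parameters of pairwise non-isometric metrics having the same flow, see Theorem \ref{thm_main}. The proof only requires that every geodesic has conjugate points.

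To our knowledge, the earlier examples of non-rigid closed surfaces all come from periodic flows or from rotational symmetry. Guillemin \cite{Guillemin} showed that every odd function on the round sphere is tangent to a conformal Zoll deformation. Croke and Kleiner \cite{CK} used Zoll metrics of revolution to produce examples on every closed manifold. Recently Abbondandolo and Mazzucchelli \cite{AM} described, among spheres of revolution with one equator, those sharing a marked length spectrum, and related this to conjugacy. Such metrics have continuous families of closed geodesics, so they leave open whether a generic convex surface is rigid. It is not: on the sphere and on the projective plane, rigidity for the flow, and hence for the length spectrum, fails on a non-empty open set of metrics, see Corollary \ref{cor_open}. We also extend Guillemin's theorem from the round sphere to all positively curved surfaces, see Theorem \ref{thm_integrable}.

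One motivation is the construction of spacelike Zoll surfaces by Mounoud and Suhr \cite[Section 5]{MS}. There a geodesic runs through several charts, each carrying its own deformation, and its closing up depends only on the \emph{sum} of their contributions. With enough charts, a deformation made in one of them can be undone in the others. This is how they obtain M\"obius strips of non-constant curvature with closed spacelike geodesics, in contrast with the rigidity of the projective plane \cite{Green,Pries}. A similar cancellation occurs here, without a Killing field and without closed geodesics. The charts are placed along a geodesic at the zeros of its Jacobi fields, and their contributions are carried by the flow to one transversal and added. One zero for each Jacobi field makes the sum an elliptic operator. A second zero leaves room for cancellation, and only on the round projective plane does it always fall back on the first.

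Several ingredients are borrowed. The cancellation of singularities of the ray transform at conjugate points is due to Stefanov and Uhlmann and to Monard, Stefanov and Uhlmann, see \cite{MSU}. Inverting a Radon transform through its normal operator inside a Nash--Moser argument is Guillemin's method \cite{Guillemin}. The closest work in this direction is that of Liu, Liu, Ures and Zhang \cite{LLUZ}. They realize every symplectic map near the identity as a return map, on a small disc transverse to a great circle, of a conformal perturbation of the round sphere. Our local normal operator and its extension to a torus are like theirs. What is needed here in addition is to control all the geodesics at once, since a perturbation made for one of them affects all those that cross it. These side effects turn out to be smoothing, and we remove them with the Fourier calculus of Guillemin and Kazhdan \cite{GK}.

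Among Finsler metrics, deformations with conjugate flows are easily obtained from symplectic maps \cite[Appendix D]{AASS}, but they do not stay Riemannian in general. Our method gives a converse: every reversible Finsler metric near a positively curved surface has the flow of a Riemannian metric, see Theorem \ref{thm_finsler}. We do not treat spheres having a geodesic free of conjugate points, and our deformations are smooth but are not claimed to be analytic.

Section \ref{sec_general} collects the geometric facts and Section \ref{sec_tame} the analytic ones. Section \ref{sec_linear} solves the linearized problem. Section \ref{sec_classes} deduces the results on conjugacy, and Section \ref{sec_finsler} deals with Finsler metrics.

\section{General surfaces with conjugate points}\label{sec_general}

Surfaces are closed and connected, and all objects are $C^\infty$. Given $(M,g)$, we write $\pi\colon SM\to M$ for the unit tangent bundle, $\alpha$ for the Liouville form, $X$ for the geodesic vector field and $\varphi_t$ for its flow. Let $\iota(p)=-p$. A function or a form on $SM$ is called even or odd according to its behaviour under $\iota^*$. Thus $\alpha$ is odd, and $X$ exchanges even and odd functions. Jacobi fields are always normal and not identically zero, so their zeros are simple.

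\begin{defi}
The surface $(M,g)$ is called focusing if every geodesic $\R\to M$ carries a pair of conjugate points.
\end{defi}

By Sturm comparison, surfaces of positive curvature are focusing.

\begin{prop}\label{prop_focusing}
On a focusing surface there is $T_0$ such that every Jacobi field vanishes in every interval of length $2T_0$. The surface is a sphere or a projective plane.
\end{prop}

\begin{proof}
The vectors whose geodesic has two conjugate points in $]-T,T[$ form an open set. These sets increase with $T$ and cover $SM$, so one of them is all of $SM$. Sturm's separation theorem gives the first claim. No geodesic of the universal cover minimizes over a length greater than $2T_0$, so this cover is compact.
\end{proof}

\begin{prop}\label{prop_p0}
Let $(M,g)$ be a focusing surface that is not a projective plane of constant curvature. Then there is $p_0\in SM$ such that every Jacobi field, along any unit speed geodesic $\gamma$, vanishes at some time $t$ with $\dot\gamma(t)\neq\pm p_0$.
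\end{prop}

\begin{proof}
Let $T(p)>0$ be the first conjugate time of $p\in SM$. It is a smooth function. Put $\Phi(p)=\varphi_{T(p)}(p)$. We never have $\Phi(p)=-p$, since $\varphi_{T(p)/2}(p)$ would then equal its opposite.

Suppose that $\Phi(p_0)\ne p_0$ for some $p_0$. A Jacobi field that vanishes at a time $t$ with $\dot\gamma(t)=\pm p_0$ also vanishes at $t\pm T(p_0)$. There $\dot\gamma=\pm\Phi(p_0)\notin\{p_0,-p_0\}$. So $p_0$ has the required property.

Suppose now that $\Phi$ is the identity. As $\Phi^*\alpha=\alpha+dT$, the function $T$ is constant. In the universal cover $\widetilde M$, all geodesics from a point $x$ reach at time $T$ a point with the same projection as $x$. By continuity it is the same point $x'$ for all of them, and $\varphi_T$ maps $S_x\widetilde M$ bijectively to $S_{x'}\widetilde M$. Collapse to a point the boundary of the disc of radius $T$ in $T_x\widetilde M$. Then $\exp_x$ induces a local homeomorphism from this sphere to $\widetilde M$, hence a homeomorphism. So $x'\ne x$, which makes $M$ a projective plane. Moreover the injectivity radius and the diameter of $\widetilde M$ both equal $T$. By Green's theorem \cite{Green} such a sphere is round. This is the excluded case.
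\end{proof}

The next statement is where the topology of $M$ enters.

\begin{prop}\label{prop_dense}
Let $g$ be any metric on the sphere or the projective plane. The functions $\pi^*h+Xu$, with $h\in C^\infty(M)$ and $u\in C^\infty(SM)$ odd, are $C^\infty$-dense among even functions.
\end{prop}

\begin{proof}
By averaging over the deck transformation we may assume that $M$ is the sphere. We recall some facts from \cite{GK}, see also \cite{PSU}. Let $\Omega_k$ be the space of complex functions on $SM$ of weight $k$ under rotation of the fibres. Then $X=\eta_++\eta_-$, where $\eta_\pm\colon\Omega_k\to\Omega_{k\pm1}$ are elliptic and $\eta_+^*=-\eta_-$. For $k\geq1$ the kernel of $\eta_-$ on $\Omega_k$ is the space of holomorphic $k$-differentials. On the sphere it is zero, so $\eta_+\colon\Omega_{k-1}\to\Omega_k$ is onto.

Let $w=\sum_{|j|\le m}w_{2j}$ be real, with $w_{2j}\in\Omega_{2j}$ and $m\geq1$. Choose $u\in\Omega_{2m-1}$ with $\eta_+u=w_{2m}$. Then $w-X(u+\bar u)$ has the same form with $m-1$ in place of $m$. After $m$ steps only a function on $M$ is left. Finite sums of this form are dense among even functions.
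\end{proof}

We will deform $g$ into $g_f=e^{2f}g$, with $f\in C^\infty(M)$. The map $p\mapsto e^{-f}p$ identifies $SM$ with the unit tangent bundle of $g_f$. The Liouville form of $g_f$ then becomes $\alpha_f=e^f\alpha$. Its Reeb field $X_f$ generates the geodesic flow $\varphi^f_t$ of $g_f$. In particular a diffeomorphism $\psi$ with $\psi^*\alpha_f=\alpha$ conjugates the flows of $g$ and $g_f$.

\section{Tame estimates}\label{sec_tame}

We write $|\cdot|_n$ for $C^n$ norms and $\|\cdot\|_n$ for the norms of the Sobolev spaces $H^n$. The sign $\lesssim$ hides a constant that may depend on $n$. The letter $d$ denotes an integer independent of $n$, which may increase from line to line.

We use Hamilton's category of smooth tame maps \cite[Part II]{Hamilton}. Spaces of sections of vector bundles over compact manifolds are tame. Products, differential operators, integration over a parameter, composition and inversion of diffeomorphisms are smooth tame maps. So is the flow of a vector field over a bounded time interval, by the variational equations, Gronwall's lemma and interpolation. A \emph{tame family} $L_f$ is a smooth tame map $(f,v)\mapsto L_fv$ that is linear in $v$. We need two theorems, \cite[II.3.1.1 and III.1.1.3]{Hamilton}.

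\begin{thm}[Hamilton]\label{thm_hamilton}
\begin{enumerate}
\item If the maps of a tame family are invertible and $(f,w)\mapsto L_f^{-1}w$ is continuous and satisfies tame estimates, then $L_f^{-1}$ is a tame family.
\item Let $\Theta$ be a smooth tame map between tame spaces, defined near $x_0$. If $D\Theta(x)$ has a tame family of right inverses for $x$ near $x_0$, then $\Theta$ has a smooth tame right inverse near $\Theta(x_0)$, which sends $\Theta(x_0)$ to $x_0$.
\end{enumerate}
\end{thm}

We also use the fact that a change of variables loses no derivative on the function. Let $c$ be a fixed cutoff function, and let $\Psi$ be $C^1$-close to a fixed diffeomorphism between open sets. The chain rule and interpolation give
\begin{equation}\label{eq_comp}
\|c\cdot(w\circ\Psi)\|_n\lesssim\|w\|_n+|\Psi|_n\|w\|_1,\qquad n\geq1.
\end{equation}
Below, $\delta$ is the Dirac measure on $\R$.

\begin{lem}\label{lem_delta}
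Let $\Phi_0(q,\xi)$ be a real function defined near a compact set $C$, with $\partial_\xi\Phi_0\ne0$ on $C\cap\Phi_0^{-1}(0)$. If $c$ is supported in $C$ and $\Phi$ is close to $\Phi_0$, then
$$q\longmapsto\int c(q,\xi)\,\delta(\Phi(q,\xi))\,d\xi$$
is a smooth function, and it depends on $(c,\Phi)$ in a smooth tame way.
\end{lem}

\begin{proof}
After a fixed partition of unity we may assume that either $\Phi$ does not vanish on the support of $c$, or $\Phi$ can replace one of the coordinates $\xi_i$ there. In the first case the integral is zero. In the second it is obtained by inverting this change of coordinates, composing, dividing by $|\partial_{\xi_i}\Phi|$, setting the new coordinate equal to $0$ and integrating over the remaining ones.
\end{proof}

Let $\T=\R^2/(2\pi\Z)^2$. An \emph{amplitude} is a real function $a(z,r,\omega)$ on $\T\times\R\times S^1$ that vanishes for $|r|\geq1$. We call it \emph{positive} if $a(z,0,\omega)>0$ for all $z$ and $\omega$. It defines an operator on functions on $\T$:
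$$P_av(z)=\int_{S^1}\int_\R a(z,r,\omega)\,v(z+r\omega)\,dr\,d\omega .$$
This is a classical pseudodifferential operator of order $-1$, with principal symbol $2\pi\int a(z,0,\omega)\delta(\omega\cdot\zeta)\,d\omega$, see \cite[Lemma B.1]{DPSU}.

\begin{lem}\label{lem_elliptic}
Let $a_0$ be a positive amplitude and let $\chi\in C^\infty(\T)$. For amplitudes $a$ near $a_0$ there are tame families $G_a$ and $C_a$ of operators on $C^\infty(\T)$ such that
$$P_a(\chi\,G_aW)=\chi W+C_aW$$
and, for $n\geq1$,
\begin{equation}\label{eq_GC}
\|G_aW\|_{n-1}+\|C_aW\|_{n+1}\lesssim\|W\|_n+|a|_{n+d}\|W\|_1 .
\end{equation}
\end{lem}

\begin{proof}
If $a$ does not depend on $z$, then $P_a$ is a Fourier multiplier. Integrating by parts twice in $r$, we bound its value at $k\in\Z^2$ by a constant times
$$|a|_2\int_{S^1}(1+|k\cdot\omega|)^{-2}d\omega\lesssim|a|_2(1+|k|)^{-1}.$$
Expanding a general amplitude in a Fourier series in $z$ gives $\|P_av\|_1\lesssim|a|_6\|v\|_0$. Since $[\partial_{z_j},P_a]=P_{\partial_{z_j}a}$, Leibniz' rule and interpolation yield
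\begin{equation}\label{eq_P}
\|P_av\|_{n+1}\lesssim|a|_6\|v\|_n+|a|_{n+6}\|v\|_0 .
\end{equation}

The operator $P_{a_0}\colon H^0\to H^1$ has a positive principal symbol. So it is Fredholm of index $0$, with smooth kernel and cokernel. Fix a smoothing operator $R$ of finite rank such that $P_{a_0}+R$ is invertible. For $|a-a_0|_7$ small, $G_a=(P_a+R)^{-1}$ exists and is uniformly bounded from $H^1$ to $H^0$. It preserves smoothness by elliptic regularity. Let $v=G_aW$. Differentiating $(P_a+R)v=W$ up to $n$ times and interpolating, we get
\begin{align*}
\|v\|_n&\lesssim\|W\|_{n+1}+\|v\|_0+\sum_{j=1}^n|a|_{j+6}\|v\|_{n-j}\\
&\lesssim\|W\|_{n+1}+\|v\|_{n-1}+|a|_{n+6}\|v\|_0 .
\end{align*}
Induction gives the bound for $G_a$ in \eqref{eq_GC}. The identity $G_a-G_{a'}=G_aP_{a'-a}G_{a'}$ gives continuity. By Theorem \ref{thm_hamilton}, $G_a$ is a tame family.

The stated identity holds with $C_a=([P_a,\chi]-\chi R)G_a$. The commutator has the amplitude $a\cdot(\chi(z+r\omega)-\chi(z))$, which is divisible by $r$. Now
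$$r\,(\partial_{z_j}v)(z+r\omega)=(r\omega_j\partial_r+\omega_j^\perp\partial_\omega)\big[v(z+r\omega)\big],$$
where $\partial_\omega$ is the angular derivative. After an integration by parts, $\partial_{z_j}\circ[P_a,\chi]=P_{a_j}$ for amplitudes with $|a_j|_n\lesssim|a|_{n+2}$. So \eqref{eq_P} gives
$$\|[P_a,\chi]v\|_{n+1}\lesssim\|v\|_{n-1}+|a|_{n+d}\|v\|_0,$$
and the bound for $C_a$ follows from that for $G_a$.
\end{proof}

\section{The linearized problem}\label{sec_linear}

In this section $(M,g)$ is focusing. The function $f$ ranges over a neighbourhood of $0$ in $C^\infty(M)$, which we shrink finitely many times without further notice.

\begin{thm}\label{thm_linear}
There are tame families $H_f$ and $U_f$ which associate with every even function $w$ on $SM$ a function $H_fw$ on $M$ and an odd function $U_fw$ on $SM$ such that
$$w=\pi^*H_fw+X_fU_fw.$$
Moreover, unless $(M,g)$ is a projective plane of constant curvature, the space
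$$\ZZ(g)=\{h\in C^\infty(M)\,;\ \pi^*h=Xu\text{ for some }u\in C^\infty(SM)\}$$
has infinite dimension.
\end{thm}

The proof occupies the whole section. We put $\Lambda=\emptyset$ for a projective plane of constant curvature, and $\Lambda=\{p_0,-p_0\}$ otherwise, with $p_0$ as in Proposition \ref{prop_p0}. In both cases every Jacobi field vanishes at a time when the velocity of the geodesic is not in $\Lambda$.

Let $w$ and $w'$ be functions on $SM$ given by tame families. We write $w\sim w'$ if the even part of $w-w'$ equals $X_fu$, where $u$ is odd and is again given by a tame family. Clearly $w\sim\iota^*w$. Also $X_fu\sim0$ for every $u$, as one sees by taking the odd part of $u$. Fix $\rho\in C_c^\infty(\R)$ with integral $1$. Since $w\circ\varphi_s^f-w=X_f\int_0^sw\circ\varphi^f_t\,dt$, we have
\begin{equation}\label{eq_average}
w\sim\int\rho(s)\,w\circ\varphi^f_s\,ds .
\end{equation}

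Next we explain how contributions from different parts of a geodesic are added. Let $D\subset\R^2$ be a disc centred at $0$, of radius less than $1/2$, which we also regard as a subset of $\T$. Let $\sigma\colon\overline D\to SM$ be an embedding transverse to $X$. Then
$$\Gamma_f\colon D\times\R\to SM,\qquad\Gamma_f(z,t)=\varphi_t^f(\sigma(z)),$$
is a local diffeomorphism. For a function $F$ supported in a fixed compact subset of $D\times\R$, let $\Gamma_{f*}F(p)$ be the sum of the values of $F$ over $\Gamma_f^{-1}(p)$. By a fixed partition of unity this is a finite sum of compositions with local inverses of $\Gamma_f$, so $\Gamma_{f*}$ is a tame family. For $W$ supported in a fixed compact subset of $D$, set
$$E_fW=\Gamma_{f*}\big(W(z)\rho(t)\big).$$
We have $X_f\Gamma_{f*}F=\Gamma_{f*}\partial_tF$, and $F-\rho\int F\,dt$ is the $t$-derivative of a function with compact support. Hence
\begin{equation}\label{eq_sum}
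\Gamma_{f*}F\sim E_f\Big(\int F(\cdot,t)\,dt\Big).
\end{equation}
No injectivity of $\Gamma_f$ is required. In particular the geodesics may close up and be traversed several times.

\begin{prop}\label{prop_local}
Let $p\in SM$. There are a transversal $\sigma$ with $\sigma(0)=p$, and functions $\chi_1,\chi_2\in C_c^\infty(D)$ with $\chi_1=1$ near $0$ and $\chi_2=1$ near $\supp\chi_1$, such that for $v\in C^\infty(\T)$
\begin{equation}\label{eq_local}
\pi^*B_fv\sim E_fP_{a_f}(\chi_1v)+K_fv .
\end{equation}
Here
\begin{enumerate}
\item $B_f\colon C^\infty(\T)\to C^\infty(M)$ is a tame family;
\item $a_f$ is a positive amplitude, smooth tame in $f$, and $P_{a_f}(\chi_1v)$ is supported in $\supp\chi_2$;
\item $K_f$ is an integral operator whose kernel lies in $C^\infty(SM\times\T)$ and is smooth tame in $f$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The charts.} Take any transversal through $p$, and let $\gamma$ be the $g$-geodesic of $p$. Each $\omega\in S^1\subset T_0D$ defines a variation of $\gamma$, whose normal part is a Jacobi field $J_\omega$. Choose a zero $t_\omega$ of $J_\omega$ with $\dot\gamma(t_\omega)\notin\Lambda$. Take coordinates $(x,y)$ centred at $\gamma(t_\omega)$ in which $\gamma(t_\omega+x)=(x,0)$. Take also a small compact interval $I$ around $0$ and a function $b\geq0$ supported in the interior of $I$, with $b(0)>0$.

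For $z$ and $f$ small, the corresponding arc of the geodesic $t\mapsto\pi\Gamma_f(z,t)$ is a graph $y=Y(x,z)$ over $I$. It reaches the abscissa $x$ at a time $\tau(x,z)$, with $\partial_x\tau>0$. Both $Y$ and $\tau$ are smooth tame in $f$. For $f=0$ and any $\omega'\in S^1$, the function $\omega'\cdot\partial_zY(x,0)$ equals $J_{\omega'}(t_\omega+x)$ up to a nowhere vanishing factor. Its zeros are therefore simple, which means that $\partial_zY$ and $\partial_x\partial_zY$ are linearly independent at $z=0$.

Simple zeros persist under perturbation and $S^1$ is compact. So we may keep finitely many of these charts, indexed by $j$, and shrink $D$ so that the following hold.
\begin{itemize}
\item[(a)] For all $z\in D$ and $\omega\in S^1$ there are $j$ and $x$ with $b_j(x)>0$ and $\omega\cdot\partial_zY_j(x,z)=0$.
\item[(b)] The vector $L_j(x,z,z')=\int_0^1\partial_zY_j(x,z+s(z'-z))\,ds$ and its derivative $\partial_xL_j$ are linearly independent on $I_j\times\overline D\times\overline D$.
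\item[(c)] The map $e_j(x,z)=\Gamma_f(z,\tau_j(x,z))$ embeds $I_j\times\overline D$ in $SM\smallsetminus\Lambda$.
\end{itemize}
The image of $e_j$ is disjoint from that of $\iota\circ e_j$, because $dx$ has opposite signs on them. We define $B_fv=\sum_jh_j$, where
\begin{equation}\label{eq_B}
h_j(x,y)=b_j(x)\int\chi_1(z')v(z')\,\delta\big(y-Y_j(x,z')\big)\,dz' .
\end{equation}
The function $h_j$ has compact support in its chart and is extended by zero. Since $\partial_zY_j\ne0$, Lemma \ref{lem_delta} shows that $B_f$ is a tame family.

Let $\tilde b_j$ be supported in the interior of $I_j$ and equal to $1$ near $\supp b_j$. Define $\theta_j$ on $SM$ by $\theta_j\circ e_j=\tilde b_j(x)\chi_2(z)$, and by zero outside the image of $e_j$. Put $\theta_j'=1-\theta_j-\iota^*\theta_j$. As $\pi^*h_j$ is even,
$$\pi^*h_j\sim2\theta_j\,\pi^*h_j+\theta_j'\,\pi^*h_j .$$
We treat the two terms separately.

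\emph{The geodesics that cross the family.} Apply \eqref{eq_average} to $\theta_j'\pi^*h_j$. The result is the image of $v$ under the integral operator whose kernel at $(q,z')\in SM\times\T$ is
$$\chi_1(z')\int\rho(s)\,\theta_j'(\varphi_s^fq)\,b_j(x_s)\,\delta\big(y_s-Y_j(x_s,z')\big)\,ds .$$
Here $(x_s,y_s)=\pi\varphi^f_sq$, and only a compact part of the chart contributes. If the argument of $\delta$ vanishes together with its $s$-derivative, then $\varphi^f_sq=\pm e_j(x_s,z')$. But $\theta_j'$ vanishes on a neighbourhood of $\pm e_j(\supp b_j\times\supp\chi_1)$, which can be taken independent of $f$. So Lemma \ref{lem_delta} applies, and the kernel is smooth and smooth tame in $f$. The sum of these operators over $j$ is $K_f$.

\emph{The geodesics of the family.} We have $\theta_j\pi^*h_j=\Gamma_{f*}F_j$, where
$$F_j(z,\tau_j(x,z))=\chi_2(z)\,h_j(x,Y_j(x,z))$$
for $x\in I_j$, and $F_j=0$ elsewhere. By \eqref{eq_sum}, $\sum_j2\theta_j\pi^*h_j\sim E_fW$ with
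$$W(z)=2\chi_2(z)\sum_j\iint b_j(x)\,\partial_x\tau_j(x,z)\,(\chi_1v)(z')\,\delta\big(Y_j(x,z)-Y_j(x,z')\big)\,dz'\,dx .$$
For fixed $x$ and $z$ the inner integral is taken over a smooth curve, so the point $z'=z$ carries no mass. Write $z'=z+r\omega$ with $r\in\R$ and $\omega\in S^1$, which covers the plane twice. Then $dz'=|r|\,dr\,d\omega$ and $Y_j(x,z')-Y_j(x,z)=r\,\omega\cdot L_j$. The factors $|r|$ cancel and
$$W(z)=\chi_2(z)\int_{S^1}\int_\R a(z,r,\omega)\,(\chi_1v)(z+r\omega)\,dr\,d\omega,$$
where
\begin{equation}\label{eq_amplitude}
a(z,r,\omega)=\sum_j\int b_j(x)\,\partial_x\tau_j(x,z)\,\delta\big(\omega\cdot L_j(x,z,z+r\omega)\big)\,dx .
\end{equation}
By (b) the zeros of $x\mapsto\omega\cdot L_j$ are simple. By Lemma \ref{lem_delta}, $a$ is smooth and smooth tame in $f$ where $z$ and $z+r\omega$ lie in $D$. Each term of \eqref{eq_amplitude} is non-negative, and by (a) their sum is positive at $r=0$.

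Choose $\kappa\in C_c^\infty(]-1,1[)$ with $\kappa(0)=1$, and set for $|r|\le1$
$$a_f=\chi_2(z)\chi_2(z+r\omega)\,a+\big(1-\chi_2(z)\big)\big(1-\chi_2(z+r\omega)\big)\kappa(r).$$
This is a positive amplitude. Since $\chi_2\chi_1=\chi_1$, we have $W=P_{a_f}(\chi_1v)$.
\end{proof}

\begin{prop}\label{prop_parametrix}
There are tame families $Q_f$, $V_f$ and $S_f$, defined on even functions $w$, with $V_fw$ odd and $S_fw$ even, such that
\begin{equation}\label{eq_parametrix}
w=\pi^*Q_fw+X_fV_fw+S_fw
\end{equation}
and
\begin{equation}\label{eq_gain}
\|S_fw\|_{n+1}\lesssim\|w\|_n+|f|_{n+d}\|w\|_1,\qquad n\geq1 .
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop_local} at every point of $SM$. Each time, choose a disc $D'$ around $0$ on which $\chi_1=1$, and $\e>0$, so small that $\Gamma_0$ embeds the closure of the box $D'\times]-\e,\e[$. Finitely many images of these boxes cover $SM$. We mark the corresponding objects with an upper index $i$, and we take a subordinate partition of unity $(\lambda^i)$.

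For $f$ small, $\Gamma_f^i$ still embeds the $i$-th box, and the image contains $\supp\lambda^i$. Let $F^i$ be $(\lambda^iw)\circ\Gamma_f^i$ on the box and zero elsewhere, and let $W^i=\int F^i\,dt$. Then $\chi^i_1W^i=W^i$ and $\Gamma^i_{f*}F^i=\lambda^iw$. By \eqref{eq_sum},
$$w\sim\sum_iE^i_fW^i .$$
Let $G^i_f$ and $C^i_f$ be given by Lemma \ref{lem_elliptic} for the amplitude $a_f^i$ and the function $\chi_1^i$. We set
\begin{equation}\label{eq_Q}
v^i=G_f^iW^i,\qquad Q_fw=\sum_iB_f^iv^i .
\end{equation}
Then \eqref{eq_local} gives
$$\pi^*Q_fw\sim w+\sum_i\big(E_f^iC_f^iW^i+K_f^iv^i\big).$$
This is \eqref{eq_parametrix}, with $-S_fw$ the even part of the last sum.

By \eqref{eq_comp}, the maps $w\mapsto W^i$ and $E_f^i$ lose no derivative on their argument. By \eqref{eq_GC}, $C_f^i$ gains one. So the terms $E^i_fC^i_fW^i$ satisfy \eqref{eq_gain}. Finally
$$\|v^i\|_0\lesssim\|w\|_1\qquad\text{and}\qquad\|K^i_fv^i\|_{n+1}\lesssim(1+|f|_{n+d})\|v^i\|_0,$$
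which bounds the other terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_linear}]
We work in Sobolev spaces of even functions. By \eqref{eq_gain}, $S_0$ is compact on $H^2$, so it is a norm limit of operators of finite rank. By Proposition \ref{prop_dense} we can choose finitely many smooth functions $c_m$ on $SM$, $k_m$ on $M$, and odd $u_m$ on $SM$, such that the operator
$$S'_fw=S_fw-\sum_m\langle w,c_m\rangle_{L^2}\,(\pi^*k_m+X_fu_m)$$
has norm at most $1/4$ on $H^2$ when $f=0$. Put
$$Q_f'=Q_f+\sum_m\langle\cdot,c_m\rangle_{L^2}k_m,\qquad V_f'=V_f+\sum_m\langle\cdot,c_m\rangle_{L^2}u_m.$$
Then \eqref{eq_parametrix} and \eqref{eq_gain} hold for the primed families.

The operators $S'_f\colon H^1\to H^2$ are uniformly bounded. As $f\to0$ they converge to $S_0'$ on smooth functions, hence uniformly on compact subsets of $H^1$. The unit ball of $H^2$ is such a subset. So for $f$ small, $S'_f$ has norm at most $1/2$ on $H^2$.

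Given a smooth even $w$, the equation $\tilde w=w+S'_f\tilde w$ thus has a unique solution in $H^2$, and $\|\tilde w\|_2\le2\|w\|_2$. By \eqref{eq_gain} and induction, $\tilde w$ is smooth and
$$\|\tilde w\|_n\lesssim\|w\|_n+|f|_{n+d}\|w\|_2,\qquad n\geq2 .$$
The resolvent identity shows that $\tilde w$ is continuous in $(f,w)$. By Theorem \ref{thm_hamilton}, $(1-S'_f)^{-1}$ is a tame family. The first assertion follows with $H_fw=Q'_f\tilde w$ and $U_fw=V'_f\tilde w$.

For the second assertion we have $f=0$ and $\Lambda=\{p_0,-p_0\}$. Take coordinates $(s,t)$ centred at $\pi(p_0)$ in which the $t$-lines are unit speed geodesics and $\partial_t=p_0$ at the origin. By (c), we may shrink this chart until the vectors $\pm\partial_t$ avoid the images of the finitely many maps $e^i_j$. Let $\mu$ be a function with compact support in the chart, with $\mu(0,0)=1$, and put
$$Ah(s)=\int\mu(s,t)\,h(s,t)\,dt .$$
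The $t$-lines are transverse to all the graphs that occur in \eqref{eq_B}. By Lemma \ref{lem_delta}, each operator $AB_0^i$ has a smooth kernel. With \eqref{eq_Q}, this gives for every $n$
\begin{equation}\label{eq_blind}
|AH_0w|_n\lesssim\|\tilde w\|_1\lesssim\|w\|_2 .
\end{equation}

The continuous linear map $\Pi h=h-H_0\pi^*h$ takes its values in $\ZZ(g)$. Assume that this space has finite dimension. All norms on it are then equivalent, so there is $m\geq2$ such that $|\Pi h|_n\lesssim|h|_m$ for every $n$. Together with \eqref{eq_blind} we get
$$|Ah|_{m+1}\lesssim|h|_m .$$
For $h=\mu\cos(ks)$ we have $Ah=\cos(ks)\int\mu^2dt$. As $k\to\infty$ the left side grows like $k^{m+1}$ and the right side like $k^m$. This is a contradiction.
\end{proof}

\section{The conjugacy classes}\label{sec_classes}

We call \emph{conjugate deformation} of $g$ a smooth family of functions $f_t$, with $t$ near $0$ in some $\R^n$ and $f_0=0$, such that $\psi_t^*\alpha_{f_t}=\alpha$ for a smooth family of diffeomorphisms $\psi_t$ of $SM$ with $\psi_0=\mathrm{id}$. The metrics $e^{2f_t}g$ then have conjugate geodesic flows.

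\begin{thm}\label{thm_main}
Let $(M,g)$ be a focusing surface, for instance a closed surface of positive curvature.
\begin{enumerate}
\item If $(M,g)$ is a projective plane of constant curvature, then every closed surface with a conjugate geodesic flow is isometric to it.
\item Otherwise, for every $N$, the metric $g$ has a conjugate deformation with $N+6$ parameters with the following property. Every neighbourhood of $0\in\R^{N+6}$ contains a submanifold of dimension $N$ along which the metrics $e^{2f_t}g$ are pairwise non-isometric.
\end{enumerate}
\end{thm}

The first point is a known consequence of the theorems of Green and Pries. The second is the new one.

\begin{thm}\label{thm_integrable}
Let $(M,g)$ be a focusing surface. A function $h$ is the derivative at $0$ of a conjugate deformation with one parameter if and only if $h\in\ZZ(g)$.
\end{thm}

On the round sphere $\ZZ(g)$ is the kernel of the Funk transform, that is, the space of functions that are odd under the antipodal map. There Theorem \ref{thm_integrable} is Guillemin's theorem.

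Both proofs come after a proposition and a lemma. Fix an $\iota$-invariant metric on $SM$. For a small $\iota$-invariant vector field $\xi$, the map $\psi_\xi(p)=\exp_p\xi(p)$ is a diffeomorphism commuting with $\iota$. Put
$$\Theta(f,\xi)=\psi_\xi^*\alpha_f .$$
This is a smooth tame map with values in the odd $1$-forms, and $\Theta(0)=\alpha$. The spaces involved are tame, since they consist of sections of vector bundles over $M$ or over $SM/\iota$.

\begin{prop}\label{prop_submersion}
If $(M,g)$ is focusing, then $D\Theta$ has a tame family of right inverses near $0$. Every $h\in\ZZ(g)$ is the first component of an element of $\ker D\Theta(0)$.
\end{prop}

\begin{proof}
We have
$$D\Theta(f,\xi)(h,\xi')=\psi_\xi^*\big(h\,\alpha_f+\mathcal L_Z\alpha_f\big),\qquad Z=\Big(\frac{d}{ds}\Big|_{s=0}\psi_{\xi+s\xi'}\Big)\circ\psi_\xi^{-1}.$$
The correspondence between the $\iota$-invariant fields $\xi'$ and $Z$ is a tame family in both directions. So it is enough to solve $h\alpha_f+\mathcal L_Z\alpha_f=\beta$ by a tame family, for $\beta$ an odd $1$-form.

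The function $w=\beta(X_f)$ is even. Put $h=H_fw$ and $u=U_fw$. The odd form $\beta-h\alpha_f-du$ vanishes on $X_f$. It therefore equals $d\alpha_f(Z',\cdot)$ for a unique field $Z'$ tangent to $\ker\alpha$, which is found by pointwise linear algebra. The field $Z=uX_f+Z'$ is $\iota$-invariant, and
$$\mathcal L_Z\alpha_f=du+d\alpha_f(Z',\cdot)=\beta-h\alpha_f .$$

If $h\in\ZZ(g)$, then $\pi^*h+Xu=0$ for some $u$, which we may replace by its odd part. The same construction with $f=0$ and $\beta=0$ gives the element of the kernel.
\end{proof}

\begin{lem}\label{lem_isometry}
Let $M$ be the sphere or the projective plane. Let $f_t$ be a smooth family of functions, with $t$ in an open subset of $\R^{N+6}$. Assume that there are points $x_i\in M$ with $f_t(x_i)=t_i$ for all $i$. Then the metrics $e^{2f_t}g$ are pairwise non-isometric along some submanifold of dimension $N$.
\end{lem}

\begin{proof}
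Isometries lift to the universal cover, so we may assume that $M=S^2$. By uniformization we may assume that $g$ is conformal to the round metric $g_*$. An isometry between two metrics of the family is then a M\"obius transformation, possibly reversing the orientation.

A smooth positive measure on $S^2$ has a conformal barycentre in the unit ball. This point is equivariant under the M\"obius group and depends smoothly on parameters \cite{DE}. Pull back $e^{2f_t}g$ by the hyperbolic translation that takes the origin to the barycentre of its area measure. We obtain a smooth family $e^{2\lambda_t}g_*$. Two of these metrics are isometric exactly when the functions $\lambda_t$ lie in the same orbit of $\mathrm O(3)$.

Consider all the smooth functions
$$t\longmapsto\int_{\mathrm O(3)}\lambda_t(Oy_1)\cdots\lambda_t(Oy_m)\,dO,\qquad m\geq1,\quad y_1,\dots,y_m\in S^2 .$$
They are constant on isometry classes. They also separate these classes. Indeed, by the Stone--Weierstrass theorem, some polynomial in the point evaluations is close to $0$ on one compact orbit and close to $1$ on another, and we may average it.

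Choose finitely many of these functions and a point $t_*$ so that the rank $k$ of their differentials at $t_*$ is as large as possible. Near $t_*$ their common level set is a connected submanifold of dimension $N+6-k$. By maximality all the other functions are constant on it, so its metrics are isometric to $e^{2f_{t_*}}g$. Since $t_i=f_t(x_i)$, this level set lies in the image of a smooth map from the M\"obius group to $\R^{N+6}$. That group has dimension $6$, so $k\geq N$. The chosen functions are injective on a small transversal to the level set, and any submanifold of dimension $N$ of this transversal will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
In the first case, the unit tangent bundle of the other surface has a fundamental group of order $4$. So this surface is a projective plane, and all its geodesics are closed. By \cite{Pries} such a metric has constant curvature. The period of the flow fixes the constant.

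In the second case put $n=N+6$. By Theorem \ref{thm_linear}, $\ZZ(g)$ contains $n$ linearly independent functions. After a change of basis we find points $x_1,\dots,x_n\in M$ and functions $h_1,\dots,h_n\in\ZZ(g)$ such that $(h_j(x_i))$ is the identity matrix. By Proposition \ref{prop_submersion}, $h_j$ is the first component of some $k_j\in\ker D\Theta(0)$.

Write $\mathbf x=(f,\xi)$ and $\ell(\mathbf x)=(f(x_1),\dots,f(x_n))$. Let $\mathcal R(\mathbf x)$ be the right inverse of $D\Theta(\mathbf x)$. The vectors
$$k_j(\mathbf x)=k_j-\mathcal R(\mathbf x)D\Theta(\mathbf x)k_j$$
lie in $\ker D\Theta(\mathbf x)$, and for $\mathbf x$ near $0$ their images under $\ell$ form a basis of $\R^n$. By adding a suitable combination of them to $\mathcal R(\mathbf x)\beta$, we obtain a tame family of right inverses for the derivative of $(\Theta,\ell)$.

By Theorem \ref{thm_hamilton}, the map $(\Theta,\ell)$ has a smooth right inverse near $(\alpha,0)$. Its values $(f_t,\xi_t)$ at the points $(\alpha,t)$ form a conjugate deformation with $f_t(x_i)=t_i$. It remains to apply Lemma \ref{lem_isometry} on the given neighbourhood of $0$.
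\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_integrable}]
Differentiating $\psi_t^*\alpha_{f_t}=\alpha$ at $t=0$ gives $h\alpha+\mathcal L_Z\alpha=0$ for some field $Z$. Evaluating on $X$ gives $\pi^*h=-X(\alpha(Z))$, so $h\in\ZZ(g)$.

Conversely, let $k\in\ker D\Theta(0)$ have first component $h$. Near $(0,k)$ consider the smooth tame map
$$\widehat\Theta(t,\mathbf x)=\Big(t,\int_0^1D\Theta(st\mathbf x)\,\mathbf x\,ds\Big).$$
For $t\neq0$ its second component is $(\Theta(t\mathbf x)-\alpha)/t$. The derivative of this component in $\mathbf x$ is $D\Theta(t\mathbf x)$, also at $t=0$. So $D\widehat\Theta$ is triangular and has a tame family of right inverses. We have $\widehat\Theta(0,k)=(0,0)$. Theorem \ref{thm_hamilton} gives a smooth curve $\mathbf x(t)$ with $\mathbf x(0)=k$ and $\widehat\Theta(t,\mathbf x(t))=(t,0)$. Then $\Theta(t\mathbf x(t))=\alpha$, and the curve $t\mathbf x(t)$ has derivative $k$ at $0$.
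\end{proof}

\begin{cor}\label{cor_open}
For every smooth closed surface of positive curvature in $\R^3$, there are uncountably many pairwise non-isometric such surfaces with a conjugate geodesic flow. On the sphere and on the projective plane, there is a non-empty open set of metrics each of which has a non-trivial deformation preserving the length spectrum.
\end{cor}

\begin{proof}
Positive curvature is an open condition, and every smooth sphere of positive curvature embeds isometrically in $\R^3$ \cite{Nirenberg}. So the first claim follows from Theorem \ref{thm_main}. For the second, take the metrics of positive non-constant curvature.
\end{proof}

\section{Finsler metrics}\label{sec_finsler}

So far we have only used the fibre of $\Theta$ over $\alpha$. We now use the fact that $\Theta$ is locally onto.

\begin{thm}\label{thm_finsler}
Let $(M,g)$ be a focusing surface. Every odd $1$-form $\beta$ on $SM$ that is sufficiently $C^\infty$-close to $\alpha$ can be written as $\psi^*\alpha_f$. Here $\psi$ is a diffeomorphism commuting with $\iota$, and $(f,\psi)\to(0,\mathrm{id})$ as $\beta\to\alpha$.

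In particular, the geodesic flow of every reversible Finsler metric sufficiently $C^\infty$-close to $g$ is conjugate to that of a Riemannian metric conformal to $g$.
\end{thm}

\begin{proof}
The first assertion follows from Proposition \ref{prop_submersion} and Theorem \ref{thm_hamilton}. Let $F^*$ be the dual norm of a Finsler metric, seen as a function on $SM$ by means of $g$. The Legendre transform and radial projection identify the Finsler geodesic flow with the Reeb flow of $\alpha/F^*$. This form is odd when the metric is reversible.
\end{proof}

Thus a small reversible perturbation may be localized anywhere in $SM$ and still be realized by a Riemannian metric. We give one illustration. The systolic ratio of a metric is the square of the length of its shortest closed geodesic, divided by its area. Zoll spheres are local maxima of this ratio \cite{ABHS2}. The following converse transfers to Riemannian metrics an argument of \'Alvarez Paiva and Balacheff \cite{APB} for contact forms.

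\begin{cor}
Let $g$ be a focusing metric that is a $C^\infty$-local maximum of the systolic ratio in its conformal class. Then all geodesics of $g$ are closed and have the same length.
\end{cor}

\begin{proof}
Let $l$ be the shortest period of $\varphi_t$. Assume that the fixed point set of $\varphi_l$, which is closed and $\iota$-invariant, is not all of $SM$. Take a non-zero even function $w\geq0$ supported in its complement, and put $\beta_\e=e^{-\e w}\alpha$.

A closed Reeb orbit of $\beta_\e$ of period less than $l$ has to meet $\supp w$. If such orbits existed for a sequence $\e\to0$, they would accumulate on a closed orbit of $X$ that meets $\supp w$ and has period at most $l$. This is impossible. So for small $\e>0$, the form $\beta_\e$ has no period less than $l$, while its volume is smaller than that of $\alpha$. By Theorem \ref{thm_finsler} it comes from a conformal metric close to $g$, whose systolic ratio is larger than that of $g$. This is a contradiction.
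\end{proof}

\end{document}
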